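\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Boundary Harnack in an arbitrary slit domain]{The $C^{1,\alpha}$ boundary Harnack principle in an arbitrary slit domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $C^{1,\alpha}$ boundary Harnack principle for even solutions that vanish on an arbitrary closed subset of a hyperplane. The slit determines a bi-H\"older change of coordinates in the hyperplane, and in these coordinates ratios of solutions are $C^{1,\alpha}$, with constants depending only on the dimension. The coefficients are measurable and close to the identity. We also obtain expansions of every order and an application to the Signorini problem. The main tool is a monotonicity formula at each integer degree.
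\end{abstract}
\maketitle

\section{Introduction}
\subsection{Slit domains and the Signorini problem}
Let $n\geq2$, write $X=(x,y)\in\R^{n}\times\R$, and identify $\R^{n}$ with $\{y=0\}$. For $x\in\R^n$ we set $B_{r}^{+}(x)=B_{r}(x)\cap\{y>0\}$ and $B_{r}'(x)=B_{r}(x)\cap\R^{n}$. Given a closed set $S\subseteq\R^{n}$, the slit, we study the problem
\begin{equation}\label{slit}
\left\{\begin{aligned}
&\mathrm{div}(A\nabla w)=0&&\mbox{in }B_{1}^{+},\\
&w=0&&\mbox{on }B_{1}'\cap S,\\
&A\nabla w\cdot e_{n+1}=0&&\mbox{on }B_{1}'\setminus S.
\end{aligned}\right.
\end{equation}
After an even reflection, $w$ solves an elliptic equation in the slit domain $B_{1}\setminus S$. A solution of the Signorini problem with zero obstacle satisfies \eqref{slit}, with $S$ its contact set. When $A=I$, so do its tangential derivatives. This is why the regularity of the free boundary is tied to the regularity of the ratio of two solutions of \eqref{slit}, see \cite{ACS08}.

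Two kinds of estimates are known for such a ratio. The first kind holds for every closed slit and gives H\"older continuity. It is due to De Silva and Savin \cite{DS20}. See also \cite{RT21}, and \cite{BKK08} for the fractional Laplacian in arbitrary open sets.

The second kind gives derivatives of the ratio, and assumes that the slit is a half-space up to a $C^{1,\alpha}$ change of variables. De Silva and Savin \cite{DS16} proved such estimates for the Laplacian and deduced that the Signorini free boundary is smooth near regular points. Zhang \cite{Z23}, adapting the degenerate equation method of \cite{TTV24}, proved a $C^{1,\alpha}$ estimate along the edge of a straight slit for H\"older coefficients. That paper is our starting point. These proofs rely on the explicit profile $\mathrm{Re}(x_{n}+iy)^{1/2}$. For $C^{1}$ slits, growth estimates were recently obtained in \cite{DHMT26}.

We show that an estimate of the second kind holds for every closed slit. We assume no flatness, density or capacity condition. The slit may be a Cantor set, or a contact set near a degenerate free boundary point.

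\subsection{Harmonic coordinates}
Such an estimate cannot hold in the variable $x$. Even for a half-space, with $z=x_{n}+iy$, the ratio $\mathrm{Re}\,z^{3/2}/\mathrm{Re}\,z^{1/2}=2x_{n}-|z|$ is not differentiable on $\R^{n}$. We therefore use coordinates adapted to the slit. We assume that $A$ is measurable, not necessarily symmetric, and that
\begin{equation}\label{hyp}
|A-I|\leq\delta,\qquad A=I\mbox{ outside }B_{1},\qquad S\subseteq\overline{B_{1}'}.
\end{equation}
The last two conditions do not restrict \eqref{slit}. For a continuous, symmetric, positive definite matrix, the first one holds near any point after a linear change of variables and a dilation.

Let $\cH$ be the completion of $C_{c}^{\infty}(\overline{\R^{n+1}_{+}})$ in the norm $\|\nabla\cdot\|_{L^{2}}$, and let $\cH_{S}$ be the closure of the functions that vanish near $S$. We call $w\in L^{2}(B_{r}^{+}(x))$ a \emph{solution} in $B_{r}^{+}(x)$ if $\zeta w\in\cH_{S}$ for all $\zeta\in C_{c}^{\infty}(B_{r}(x))$, and $\int A\nabla w\cdot\nabla\phi=0$ for all $\phi\in\cH_{S}$ with compact support in $B_{r}(x)$.

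Let $\mathcal{P}_{k}$ be the space of harmonic polynomials of degree less than $k$ that are even in $y$. By taking traces, it is isomorphic to the space of polynomials of degree less than $k$ on $\R^{n}$. For each $P\in\mathcal{P}_{k}$ the Lax--Milgram lemma gives a unique entire solution $v_{P}$ with $v_{P}-P\in\cH$, see Appendix~\ref{app}.

\begin{definition}
We set $E_{k}=\{v_{P}:P\in\mathcal{P}_{k}\}$ and $h=v_{1}$. The function $h$ is positive in $\{y>0\}$ by the maximum principle. The \emph{harmonic coordinates} of $(A,S)$ are
\begin{equation*}
Y=\Big(\frac{v_{x_{1}}}{h},\cdots,\frac{v_{x_{n}}}{h}\Big).
\end{equation*}
\end{definition}

\subsection{\texorpdfstring{$C^{1,\alpha}$}{C1a} boundary Harnack principle}
Our main result is the following.

\begin{theorem}\label{main}
There are $\delta,\alpha,C>0$, depending only on $n$, such that the following holds for every matrix $A$ and every closed set $S$ satisfying \eqref{hyp}.
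\begin{itemize}
\item[(a)] $Y$ extends continuously to $\R^{n}$, and $Y:\R^{n}\to\R^{n}$ is a homeomorphism. For $x,x'\in B_{1}'$,
\begin{equation*}
C^{-1}|x-x'|^{3}\leq|Y(x)-Y(x')|\leq C|x-x'|^{\alpha}.
\end{equation*}
\item[(b)] If $w$ is a solution in $B_{1}^{+}$, then $w/h$ extends continuously to $B_{1}'$, and there is a function $G$ such that
\begin{equation*}
\frac{w}{h}=G\circ Y\ \mbox{ on }B_{1/2}',\qquad\|G\|_{C^{1,\alpha}(\R^{n})}\leq C\|w\|_{L^{2}(B_{1}^{+})}.
\end{equation*}
\end{itemize}
In particular, if $w_{1},w_{2}$ are solutions and $w_{2}/h\geq c_{0}>0$, then $w_{1}/w_{2}$ is a $C^{1,\alpha}$ function of $Y$ on $B_{1/2}'$.
\end{theorem}

\begin{remark}
Let $\Omega\subseteq\R^{n}$ be any open set. Suppose $w$ is bounded and continuous, $(-\Delta)^{1/2}w=0$ in $\Omega\cap B_{1}'$, and $w=0$ in $B_{1}'\setminus\Omega$. Its Poisson extension is a solution with $A=I$ and $S=\overline{B_{1}'}\setminus\Omega$. So Theorem~\ref{main} is also a $C^{1,\alpha}$ boundary Harnack principle for the half-Laplacian in arbitrary open sets.
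\end{remark}

The theorem rests on an expansion of arbitrary order, in which $E_{k}$ takes the place of the Taylor polynomials. For $x\in\R^{n}$ and $0<\rho\leq r$ we write
\begin{equation*}
\|w\|_{x,r}=\Big(\fint_{B_{r}^{+}(x)}w^{2}\Big)^{1/2},\qquad\sigma_{x}(\rho,r)=\min_{v\in E_{k}\setminus\{0\}}\frac{\|v\|_{x,\rho}}{\|v\|_{x,r}}.
\end{equation*}

\begin{theorem}\label{expansion}
Let $k\geq1$ be an integer and $\gamma\in(0,1]$. There are $\delta,\beta,C>0$, depending only on $(n,k,\gamma)$, such that under \eqref{hyp} the following holds for all $x\in\R^{n}$ and $r>0$. The seminorm $\|\cdot\|_{x,r}$ is a norm on $E_{k}$, and for $0<\rho\leq r$,
\begin{equation}\label{doubling}
\sigma_{x}(\rho,r)\geq C^{-1}(\rho/r)^{k+\gamma}.
\end{equation}
For each solution $w$ in $B_{r}^{+}(x)$ there is a unique $T_{x}^{k}w\in E_{k}$ such that for all $0<\rho\leq r$,
\begin{equation}\label{remainder}
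\|w-T_{x}^{k}w\|_{x,\rho}\leq C\min\Big\{(\rho/r)^{\beta}\sigma_{x}(\rho,r),\ (\rho/r)^{k-\gamma}\Big\}\|w\|_{x,r}.
\end{equation}
If $A=I$, one can take $\gamma=0$.
\end{theorem}

Thus the remainder decays faster than every nonzero element of $E_{k}$, by a fixed power. The two sides of this gap move with the slit. For $A=I$ and $S=\emptyset$ the remainder can vanish to order exactly $k$, while at an interior point of a slit some element of $E_{k}$ vanishes to order $k$.

\subsection{The free boundary for rough coefficients}
A solution of the Signorini problem is a function $u\in H^{1}(B_{1}^{+})\cap C(B_{1}^{+}\cup B_{1}')$ with $u\geq0$ on $B_{1}'$ and $\int A\nabla u\cdot\nabla\phi\geq0$ for all $\phi\in H^{1}$ that have compact support in $B_{1}$ and satisfy $u+\phi\geq0$ on $B_{1}'$. For H\"older coefficients, the regular part of the free boundary is studied in \cite{RS17}. Since Theorem~\ref{main} needs no information on the slit, we can apply it to $u$ itself, at all free boundary points and without differentiating the equation.

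\begin{theorem}\label{signorini}
Let $\gamma\in(0,1/2)$, let $|A-I|\leq\delta(n,\gamma)$, and let $u$ solve the Signorini problem. Let $S$ be the closure of $\{u=0\}\cap B_{1}'$, and let $Y$ be its harmonic coordinates. Then $u/h=G\circ Y$ on $B_{1/2}'$ with $G\in C^{1,\alpha}$, and
\begin{equation*}
S\cap B_{1/2}'=\{G\circ Y\leq0\}\cap B_{1/2}'.
\end{equation*}
At each free boundary point $x_{0}\in B_{1/2}'$ one of the following holds.
\begin{itemize}
\item[(i)] $\nabla G(Y(x_{0}))\neq0$. Then near $x_{0}$ the free boundary is a $C^{1,\alpha}$ hypersurface in the coordinates $Y$, and $S$ is one of its two sides.
\item[(ii)] $\nabla G(Y(x_{0}))=0$. Then $|u(X)|\leq C\|u\|_{L^{2}(B_{1}^{+})}|X-x_{0}|^{2-\gamma}$ in $B_{1/4}^{+}(x_{0})$.
\end{itemize}
\end{theorem}

\subsection{A monotonicity formula}
When $A=I$, the main estimates use the boundary condition only through the inequality $w\,\partial_{y}w\geq0$ on $\R^{n}$.

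\begin{definition}
For an open set $\Omega\subseteq\R^{n+1}$, the class $\cK(\Omega)$ consists of the harmonic functions $w$ in $\Omega\cap\{y>0\}$ that are locally $H^{1}$ up to $\Omega\cap\R^{n}$ and satisfy
\begin{equation}\label{sign}
\int_{\{y>0\}}\nabla w\cdot\nabla(\zeta w)\leq0\quad\mbox{for all }0\leq\zeta\in C_{c}^{\infty}(\Omega).
\end{equation}
\end{definition}

This class contains the solutions for any slit or any nonnegative Robin coefficient, and the difference of two Signorini solutions with the same obstacle. For each integer $k\geq1$ we construct a quadratic form in the Cauchy data on half-spheres that is monotone in the radius for all $w\in\cK$. One consequence is a three-ball inequality with no loss in the exponent.

\begin{proposition}\label{three}
If $w\in\cK(B_{R})$, $k\geq1$ is an integer and $0<r\leq\rho\leq R$, then
\begin{equation*}
\rho^{-k}\|w\|_{0,\rho}\leq C(n,k)\big(r^{-k}\|w\|_{0,r}+R^{-k}\|w\|_{0,R}\big).
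\end{equation*}
\end{proposition}

The form is stationary only on homogeneous harmonic polynomials of degree $k$. It is positive on those that are even in $y$ and negative on those that are odd in $y$. These two types cannot occur for the same slit at the same scale, and this gives the exponent $\beta$ in \eqref{remainder}. For $k=2$ the formula also shows that $Y$ has no critical points when the slit is replaced by a smooth Robin condition, which leads to the injectivity of $Y$.

\subsection{More comments}
Several ideas are borrowed. Sign conditions like \eqref{sign} underlie the Monneau type formulas of \cite{GP09}, where one of the two solutions is a polynomial. Integer thresholds also appear in the frequency gaps of \cite{FS24} for homogeneous Signorini solutions. Building a monotone quadratic form from the positivity of a symbol is the idea of the Kalman--Yakubovich--Popov lemma, see \cite{W72}. The perturbation argument in Section~\ref{sec exp} is an invariant cone argument, as in \cite{MS88}. Corrected polynomials and harmonic coordinates come from homogenization \cite{AL87,OZ07}. In that setting harmonic coordinates are injective in the plane \cite{AN01}, but their Jacobian can change sign in dimension three \cite{BMN04}.

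Unlike \cite{Z23}, we treat only equations with zero right-hand side. The exponents $\alpha$ and $\beta$ are obtained by compactness and are not explicit.

\section{A monotonicity formula at integer degrees}\label{sec mono}
We fix an integer $k\geq1$. Constants in this section depend only on $n$ and $k$.

\subsection{The quadratic form}
Let $\mathbb{S}^{n}_{+}$ be the upper half-sphere, $\Lambda_{z}=z(z+n-1)$ and $k_{*}=k+\frac{n-1}{2}$. If $w$ is harmonic, then $W(t,\cdot)=e^{-kt}w(e^{t}\cdot)$ satisfies
\begin{equation*}
\ddot{W}+2k_{*}\dot{W}+\Lambda_{k}W+\Delta_{\mathbb{S}}W=0\quad\mbox{on }\mathbb{S}^{n}_{+}.
\end{equation*}
We regard $\bW=(W,\dot{W})$ as a curve in $\mathcal{X}=H^{1}(\mathbb{S}^{n}_{+})\times L^{2}(\mathbb{S}^{n}_{+})$, and set
\begin{equation*}
Q_{0}(\bW)=\int_{\mathbb{S}^{n}_{+}}(W\dot{W}+k_{*}W^{2}),\qquad\cB(\bW)=\int_{\mathbb{S}^{n}_{+}}(\dot{W}^{2}+|\nabla_{\mathbb{S}}W|^{2}-\Lambda_{k}W^{2}).
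\end{equation*}
Taking $\zeta=\chi(t)e^{-2k_{*}t}$ in \eqref{sign} gives $\int(\chi\cB+\dot{\chi}Q_{0})dt\leq0$. So for $w\in\cK$,
\begin{equation}\label{Q0}
\frac{d}{dt}Q_{0}(\bW)\geq\cB(\bW)\quad\mbox{in the sense of distributions}.
\end{equation}
The form $\cB$ has negative directions. We remove them by adding a total derivative. Let $\cZ=\cZ^{+}\oplus\cZ^{-}$ be the space of homogeneous harmonic polynomials of degree $k$, split into its even and odd parts in $y$. We identify $Z\in\cZ$ with $(Z|_{\mathbb{S}^{n}_{+}},0)\in\mathcal{X}$.

\begin{proposition}\label{form}
There are bounded quadratic forms $Q_{1}$ and $D$ on $\mathcal{X}$ such that:
\begin{itemize}
\item[(i)] $\cB(\bW)+\frac{d}{dt}Q_{1}(\bW)=D(\bW)$ for every harmonic $H^{1}$ function in a half-annulus;
\item[(ii)] $D$ is comparable to $\dist_{\mathcal{X}}(\cdot,\cZ)^{2}$;
\item[(iii)] $Q=Q_{0}+Q_{1}$ is positive definite on $\cZ^{+}$ and negative definite on $\cZ^{-}$.
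\end{itemize}
In particular, for $w\in\cK$ we have the monotonicity formula
\begin{equation}\label{mono}
\frac{d}{dt}Q(\bW)\geq D(\bW)\geq0.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal{Y}$ run over an orthonormal basis of spherical harmonics on $\mathbb{S}^{n-1}$, and let $\ell$ be its degree. The sector of $\mathcal{Y}$ consists of the functions $f(y)\mathcal{Y}(x/|x|)$ on $\mathbb{S}^{n}_{+}$. It has an orthonormal basis of Neumann eigenfunctions $\psi_{j}$, $j=\ell,\ell+2,\cdots$, with eigenvalues $\Lambda_{j}$ and traces $\tau_{j}\mathcal{Y}$ on the equator, where $\tau_{j}\neq0$. A sector with $\ell\leq k$ contains one line of $\cZ$, whose parity in $y$ is that of $k-\ell$, and these lines span $\cZ$.

We define $Q_{1}$ and $D$ separately in each sector. With $W_{j}=\langle W,\psi_{j}\rangle$,
\begin{equation*}
\cB=\sum_{j}\big(\dot{W}_{j}^{2}+(\Lambda_{j}-\Lambda_{k})W_{j}^{2}\big).
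\end{equation*}
For $\ell\geq k$ the choice $Q_{1}=0$, $D=\cB$ has all three properties, with uniform constants. Finitely many sectors remain. We fix one of them and put $\kappa=k-\ell\geq1$.

\smallskip
\emph{Step 1: Diagonalization.} To each $j$ we attach the two exponents $p_{j}^{+}=j-k$ and $p_{j}^{-}=-(j+k+n-1)$. All these exponents are distinct integers. Define
\begin{equation*}
\xi_{p_{j}^{\pm}}=\tau_{j}^{-1}(\dot{W}_{j}-p_{j}^{\mp}W_{j}).
\end{equation*}
For $p=p_{j}^{\pm}$ we have $\dot{\xi}_{p}-p\xi_{p}=\tau_{j}^{-1}(\ddot{W}_{j}+2k_{*}\dot{W}_{j}+(\Lambda_{k}-\Lambda_{j})W_{j})$. This distribution does not depend on $j$, because $\psi_{j}/\tau_{j}-\psi_{j'}/\tau_{j'}$ vanishes on the equator and is a test function for the equation of $W$. Hence for all exponents $p,q$,
\begin{equation}\label{ode}
\frac{d}{dt}(\xi_{q}-\xi_{p})=q\xi_{q}-p\xi_{p}.
\end{equation}
Put $\omega_{j}=\tau_{j}^{2}/(2j+n-1)$. Define the masses $\mu_{p}=\omega_{j}/p$ for $p=p_{j}^{+}\neq0$, $\mu_{p}=\omega_{j}/|p|$ for $p=p_{j}^{-}$, and $\mu_{0}=0$. Expanding the squares gives
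\begin{equation}\label{Bsum}
\dot{W}_{j}^{2}+(\Lambda_{j}-\Lambda_{k})W_{j}^{2}=\sum_{p=p_{j}^{\pm}}\mu_{p}p^{2}\xi_{p}^{2},\qquad\mbox{so}\quad\cB=\sum_{p}\mu_{p}p^{2}\xi_{p}^{2}.
\end{equation}

\smallskip
\emph{Step 2: The masses.} The $z$-homogeneous harmonic function in the sector equals
\begin{equation*}
\Psi_{z}=|x|^{\ell}\,\mathcal{Y}\Big(\frac{x}{|x|}\Big)\,{}_{2}F_{1}\Big(\frac{\ell-z}{2},\frac{\ell+z+n-1}{2};\ell+\frac{n}{2};|x|^{2}\Big)\quad\mbox{on }\mathbb{S}^{n}_{+}.
\end{equation*}
By Gauss's connection formula, $\Psi_{z}=(a(z)+b(z)y+O(y^{2}))\mathcal{Y}$ near the equator, with
\begin{equation*}
a(z)=\frac{\sqrt{\pi}\,\Gamma(\ell+\frac{n}{2})}{\Gamma(\frac{\ell-z+1}{2})\Gamma(\frac{\ell+z+n}{2})},\qquad b(z)=\frac{-2\sqrt{\pi}\,\Gamma(\ell+\frac{n}{2})}{\Gamma(\frac{\ell-z}{2})\Gamma(\frac{\ell+z+n-1}{2})}.
\end{equation*}
Green's formula gives $(\Lambda_{j}-\Lambda_{z})\langle\Psi_{z},\psi_{j}\rangle=-\tau_{j}b(z)$. We take the trace of the expansion of $\Psi_{z}$, which converges in $H^{1}$, and use the reflection formula for $\Gamma$. The result is
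\begin{equation}\label{NtD}
\sum_{j}\omega_{j}\Big(\frac{1}{j-z}+\frac{1}{j+z+n-1}\Big)=-\frac{a(z)}{b(z)}=-g(z)\cot\frac{\pi(z-\ell)}{2},
\end{equation}
where
\begin{equation*}
g(z)=\frac{1}{2}\cdot\frac{\Gamma(\frac{z-\ell+1}{2})}{\Gamma(\frac{z-\ell+2}{2})}\cdot\frac{\Gamma(\frac{z+\ell+n-1}{2})}{\Gamma(\frac{z+\ell+n}{2})}.
\end{equation*}
Since $\log\Gamma$ is strictly convex, $g>0$ and $g'<0$ on $[\ell,\infty)$. Comparing residues in \eqref{NtD} gives $\omega_{j}=\frac{2}{\pi}g(j)$. So $\omega_{j}$ is decreasing and of order $1/j$, and $\sum|\mu_{p}|<\infty$. The exponents with $|p|\leq\kappa$ are $-\kappa,-\kappa+2,\cdots,\kappa$. We conclude that
\begin{equation}\label{masses}
\mu_{p}+\mu_{-p}=\frac{\omega_{k+p}-\omega_{k-p}}{p}<0\ \mbox{ for }0<p\leq\kappa,\qquad\mu_{p}>0\ \mbox{ for }|p|>\kappa.
\end{equation}
The total mass $\Sigma=\sum_{p}\mu_{p}$ is the constant term of the Laurent series of \eqref{NtD} at $z=k$. Therefore
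\begin{equation}\label{total}
\Sigma=0\ \mbox{ if }\kappa\mbox{ is odd},\qquad\Sigma=-\frac{2}{\pi}g'(k)>0\ \mbox{ if }\kappa\mbox{ is even}.
\end{equation}

\smallskip
\emph{Step 3: Reduction to finitely many exponents.} For $p\neq q$, \eqref{ode} gives the identity
\begin{equation}\label{pair}
q^{2}\xi_{q}^{2}+\frac{pq}{q-p}\frac{d}{dt}(\xi_{q}-\xi_{p})^{2}=p^{2}\xi_{p}^{2}+\frac{q+p}{q-p}(q\xi_{q}-p\xi_{p})^{2}.
\end{equation}
Let $p_{*}$ have the least modulus among the exponents with $|p|>\kappa$. Let $\cF$ be the set of exponents with $|p|\leq|p_{*}|$, and $N=\#\cF$. By \eqref{Bsum}, the squared norm of $\mathcal{X}$ on the sector is comparable to $\sum_{p\in\cF}\xi_{p}^{2}+\sum_{q\notin\cF}\mu_{q}q^{2}\xi_{q}^{2}$. So the forms
\begin{equation*}
Q'=\sum_{q\notin\cF}\mu_{q}\frac{p_{*}q}{q-p_{*}}(\xi_{q}-\xi_{p_{*}})^{2},\qquad D'=\sum_{q\notin\cF}\mu_{q}\frac{q+p_{*}}{q-p_{*}}(q\xi_{q}-p_{*}\xi_{p_{*}})^{2}
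\end{equation*}
are bounded. The fractions in $D'$ lie between two positive constants. By \eqref{pair},
\begin{equation*}
\cB+\frac{d}{dt}Q'=D'+\cB_{\cF},\qquad\cB_{\cF}=\sum_{p\in\cF}\tilde{\mu}_{p}p^{2}\xi_{p}^{2},
\end{equation*}
where $\tilde{\mu}$ is obtained from $\mu$ by moving all the mass outside $\cF$ to $p_{*}$.

\smallskip
\emph{Step 4: The finite part.} Let $\Pi(z)=\prod_{p\in\cF}(z-p)$ and $\Pi_{p}(z)=\Pi(z)/(z-p)$. We use the linear coordinates
\begin{equation*}
\phi_{m}=\sum_{p\in\cF}\frac{p^{m}\xi_{p}}{\Pi'(p)},\qquad0\leq m\leq N-1.
\end{equation*}
For $m\leq N-2$ we have $\sum_{p}p^{m}/\Pi'(p)=0$, so \eqref{ode} gives $\dot{\phi}_{m}=\phi_{m+1}$. It follows that $\xi_{p}=\Pi_{p}(\partial_{t})\phi_{0}$.

Let $R$ be a real polynomial of degree less than $N$, and write $|R(is)|^{2}=\sum c_{m}s^{2m}$. Repeated use of the product rule shows that $(R(\partial_{t})\phi_{0})^{2}-\sum c_{m}\phi_{m}^{2}$ is the derivative of a quadratic form in $\phi_{0},\cdots,\phi_{N-2}$. So, up to such a derivative, a linear combination of squares is determined by the corresponding combination of the $|R(is)|^{2}$, which we call its symbol. The symbol of $\cB_{\cF}$ is the even polynomial
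\begin{equation*}
\mathcal{S}(s)=|\Pi(is)|^{2}\sum_{p\in\cF\setminus\{0\}}\tilde{\mu}_{p}\frac{p^{2}}{p^{2}+s^{2}}.
\end{equation*}
Put $M=\sum_{|p|>\kappa}\mu_{p}>0$. By \eqref{masses}, the last sum is at least
\begin{equation*}
\frac{Mp_{*}^{2}}{p_{*}^{2}+s^{2}}-\frac{(M-\Sigma)\kappa^{2}}{\kappa^{2}+s^{2}}=\frac{M(p_{*}^{2}-\kappa^{2})s^{2}}{(p_{*}^{2}+s^{2})(\kappa^{2}+s^{2})}+\frac{\Sigma\kappa^{2}}{\kappa^{2}+s^{2}}.
\end{equation*}
Note that $0\in\cF$ exactly when $\kappa$ is even. In both cases of \eqref{total} we therefore have $\mathcal{S}(0)=0$ and $\mathcal{S}(s)\geq c\sum_{m=1}^{N-1}s^{2m}$ for some $c>0$. The difference of the two sides is even and nonnegative. Hence it equals $|R(is)|^{2}$ for a real polynomial $R$ of degree less than $N$, and $R(0)=0$. So there is a quadratic form $Q''$ with
\begin{equation*}
\cB_{\cF}+\frac{d}{dt}Q''=D'':=c\sum_{m=1}^{N-1}\phi_{m}^{2}+(R(\partial_{t})\phi_{0})^{2}.
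\end{equation*}
Now $Q_{1}=Q'+Q''$ and $D=D'+D''$ satisfy (i). By \eqref{ode}, $D$ vanishes on solutions that do not depend on $t$, and so on the line of $\cZ$ in the sector. Moreover $D+\phi_{0}^{2}$ is comparable to the squared norm. This proves (ii).

\smallskip
\emph{Step 5: The sign of $Q$.} Take $w=|X|^{z}\Psi_{z}$ with $z=k+\varepsilon$, so that $\bW=e^{\varepsilon t}(\Psi_{z},\varepsilon\Psi_{z})$. An integration by parts gives $\frac{d}{dt}Q_{0}=\cB+a(z)b(z)$ at $t=0$. By (i) and (ii),
\begin{equation*}
2\varepsilon\,Q(\Psi_{z},\varepsilon\Psi_{z})=a(z)b(z)+O(\varepsilon^{2}).
\end{equation*}
By the duplication formula, $a(z)b(z)$ is a smooth positive multiple of $-1/\Gamma(\ell-z)=(-1)^{\kappa}\kappa!\,\varepsilon+O(\varepsilon^{2})$. Letting $\varepsilon\to0$, we get $(-1)^{\kappa}Q(\Psi_{k},0)>0$, which is (iii).
\end{proof}

\subsection{Slow and fast functions}
By \eqref{sign}, a function $w\in\cK$ satisfies the Caccioppoli inequality, and the even extension of $w^{2}$ is subharmonic. In particular, $\|w\|_{0,r}$ is nondecreasing in $r$ when $w\in\cK(B_{R})$. We write
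\begin{equation*}
H(r)=r^{-k}\|w\|_{0,r},\qquad\mathcal{N}(t)=\int_{t-1}^{t}\|\bW\|_{\mathcal{X}}^{2},
\end{equation*}
\begin{equation*}
\Phi(t)=\int_{t-1}^{t}Q(\bW),\qquad d(t)=\int_{t-1}^{t}D(\bW).
\end{equation*}
By \eqref{mono}, $\Phi'\geq d$. In particular $\Phi(t+1)-\Phi(t-1)\geq d(t)$.

\begin{lemma}\label{limit}
Let $w_{i}\in\cK(\{e^{-1}<|X|<1\})$ satisfy $\mathcal{N}_{i}(0)\leq C$ and $d_{i}(0)\to0$. Then a subsequence converges in $H^{1}$ of the half-annulus to an element of $\cZ^{+}\cup\cZ^{-}$.
\end{lemma}
\begin{proof}
Let $Z_{i}(t)$ be the $L^{2}(\mathbb{S}^{n}_{+})$ projection of $W_{i}(t)$ onto $\cZ$. By Proposition~\ref{form}(ii), $\bW_{i}-(Z_{i},0)\to0$ in $L^{2}((-1,0);\mathcal{X})$, and so $\dot{Z}_{i}\to0$ in $L^{2}$. Hence a subsequence converges in $H^{1}$ to some $Z\in\cZ$. Condition \eqref{sign} passes to the limit, so $Z\partial_{y}Z\geq0$ on $\R^{n}$. This polynomial is homogeneous of odd degree $2k-1$, so it vanishes on $\R^n$. Therefore $Z=0$ on $\R^{n}$ or $\partial_{y}Z=0$ on $\R^{n}$.
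\end{proof}

\begin{lemma}
If $w\in\cK(B_{R})$ and $e^{t+1}\leq R$, then
\begin{equation}\label{upper}
|\Phi(t)|+\mathcal{N}(t)\leq CH(e^{t+1})^{2}.
\end{equation}
If $e^{t+1}<R$, then also
\begin{equation}\label{lower}
H(e^{t})^{2}\leq C\big(\Phi(t+1)-\Phi(t-1)+|\Phi(t)|\big).
\end{equation}
\end{lemma}
\begin{proof}
The first estimate is the Caccioppoli inequality. By subharmonicity, $H(e^{t})^{2}\leq C\mathcal{N}(t)$. So it suffices to show that $\mathcal{N}(t)\leq C(d(t)+|\Phi(t)|)$. If this fails, then rescaling and Lemma~\ref{limit} give a nonzero $Z\in\cZ^{+}\cup\cZ^{-}$ with $Q(Z)=0$. This contradicts Proposition~\ref{form}(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{three}]
The case $\rho\geq e^{-2}R$ is trivial. Otherwise, for $t=\log\rho$, the values of $\Phi$ in \eqref{lower} lie between $\Phi(\log r-1)$ and $\Phi(\log R-1)$. Now use \eqref{upper}.
\end{proof}

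\begin{definition}
A function $v\in\cK(\R^{n+1})$ is \emph{slow} if $\Phi\leq0$ for all $t$. A function $f\in\cK(B_{R})$ is \emph{fast} if $\Phi\geq0$ for all $t<\log R$.
\end{definition}

By monotonicity and \eqref{upper}, $v$ is slow if $H_{v}(r)\to0$ as $r\to\infty$. By \eqref{lower},
\begin{equation}\label{coercive}
H_{v}(e^{t})^{2}\leq-C\Phi_{v}(t-1)\ \mbox{ for slow }v,\qquad H_{f}(e^{t})^{2}\leq C\Phi_{f}(t+1)\ \mbox{ for fast }f.
\end{equation}
So only the zero function is both slow and fast. Using monotonicity and \eqref{upper} again,
\begin{equation}\label{growth}
H_{v}(r)\leq CH_{v}(\rho)\quad\mbox{and}\quad H_{f}(\rho)\leq CH_{f}(r)\qquad\mbox{for }\rho\leq r.
\end{equation}
The next lemma says that these two bounds cannot both be nearly attained for one linear boundary condition.

\begin{lemma}\label{gap}
For each $\varepsilon>0$ there is $\theta_{0}=\theta_{0}(n,k,\varepsilon)>0$ with the following property. If $v$ is slow, $f$ is fast in $B_{1}$, $\|v\|_{0,1}=\|f\|_{0,1}=1$ and $v+f\in\cK(B_{1})$, then
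\begin{equation*}
\|f\|_{0,\theta}\leq\varepsilon\|v\|_{0,\theta}\quad\mbox{for all }\theta\leq\theta_{0}.
\end{equation*}
\end{lemma}
\begin{proof}
Suppose that this fails for a sequence of triples $(v,f,\theta)$ with $\theta\to0$. In this proof constants may depend on $\varepsilon$. By \eqref{growth}, $c\leq\varepsilon H_{v}(\theta)\leq H_{f}(\theta)\leq C$. By \eqref{growth} again, $H_{v}$ and $H_{f}$ lie between two positive constants on $[\theta,1]$. Then \eqref{upper} and \eqref{coercive} show that on $J=[\log\theta+2,-2]$,
\begin{equation*}
c\leq-\Phi_{v}\leq C,\qquad c\leq\Phi_{f}\leq C,\qquad\mathcal{N}_{v}+\mathcal{N}_{f}\leq C.
\end{equation*}
Hence $\int_{J}(d_{v}+d_{f})\leq C$, and there are $t\in J$ with $d_{v}(t)+d_{f}(t)\to0$. We rescale by $e^{t}$ and apply Lemma~\ref{limit} to $v$, $f$ and $v+f$. The limits $Z_{v}$, $Z_{f}$ and $Z_{v}+Z_{f}$ all lie in $\cZ^{+}\cup\cZ^{-}$. Since $Q(Z_{v})<0<Q(Z_{f})$, the polynomial $Z_{v}$ is odd, $Z_{f}$ is even, and both are nonzero. Their sum is then neither even nor odd, a contradiction.
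\end{proof}

\section{Expansions in average sense}\label{sec exp}
In Sections~\ref{sec exp}--\ref{sec main} we replace the slit by a Robin condition. We fix $0\leq V\in C_{c}^{\infty}(B_{2}')$, and a solution now means a weak solution of
\begin{equation}\label{robin}
\mathrm{div}(A\nabla w)=0\ \mbox{ in }\{y>0\},\qquad A\nabla w\cdot e_{n+1}=Vw\ \mbox{ on }\R^{n}.
\end{equation}
The objects $v_{P},E_{k},h,Y,\sigma_{x}$ are defined as before. \emph{No constant will depend on $V$.} This allows us to pass to an arbitrary slit in Appendix~\ref{app}. A bar marks the objects for the matrix $I$ and the same $V$. Until Section~\ref{sec main} the location and size of the supports of $V$ and $A-I$ play no role, so we may translate along $\R^n$ and dilate. In this section the center $x$ is fixed, and we omit it from the notation.

\subsection{The Laplacian}
For $A=I$, solutions of \eqref{robin} are smooth up to $\R^{n}$ and belong to $\cK$. By the Sobolev inequality,
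\begin{equation}\label{sobolev}
\|g\|_{r}\leq Cr^{-\frac{n-1}{2}}\|\nabla g\|_{L^{2}}\quad\mbox{for }g\in\cH.
\end{equation}
So every element of $\bar{E}_{k}$ is slow about every center. By \eqref{growth}, $\|\cdot\|_{r}$ is a norm on $\bar{E}_{k}$, and
\begin{equation}\label{bar doubling}
\bar{\sigma}(\rho,r)\geq c(\rho/r)^{k}.
\end{equation}

\begin{proposition}\label{laplace}
Let $A=I$ and let $w$ be a solution in $B_{r}^{+}(x)$. There is a unique $v\in\bar{E}_{k}$ such that the trace of $w-v$ on $\R^n$ vanishes to order at least $k$ at $x$. It satisfies $\|v\|_{r}\leq C\|w\|_{r}$ and $\|w-v\|_{\theta r}\leq C\theta^{k}\|w\|_{r}$ for $\theta\leq1$. Moreover, for every $\varepsilon>0$,
\begin{equation*}
\|w-v\|_{\theta r}\leq\varepsilon\,\bar{\sigma}(\theta r,r)\|w\|_{r}\quad\mbox{for }\theta\leq\theta_{1}(n,k,\varepsilon).
\end{equation*}
\end{proposition}
\begin{proof}
Let $x=0$ and $r=1$. We first show that a solution $f$ whose trace vanishes to order at least $k$ is fast. The lowest nonzero homogeneous term of its Taylor series, if there is one, is harmonic. By \eqref{robin} its normal derivative vanishes on $\R^{n}$. So it is even in $y$ and has nonzero trace, and its degree is at least $k$. Hence, as $t\to-\infty$, $\bW(t)$ converges to an element of $\cZ^{+}$, possibly zero. Thus $\Phi\geq0$.

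It follows that the map sending $v\in\bar{E}_{k}$ to the Taylor polynomial of order $k-1$ of its trace is injective. By counting dimensions it is bijective. This gives $v$, and $f=w-v$ is fast.

To bound $v$, we may assume $\|w\|_{1}\leq\|v\|_{1}=1$, so that $\|f\|_{1}\leq2$. Lemma~\ref{gap}, with $\theta=\theta_{0}(n,k,1/4)$, gives $\|f\|_{\theta}\leq\frac{1}{2}\|v\|_{\theta}$. Therefore
\begin{equation*}
\|w\|_{1}\geq\|w\|_{\theta}\geq\tfrac{1}{2}\|v\|_{\theta}\geq c.
\end{equation*}
So in general $\|v\|_{1}+\|f\|_{1}\leq C\|w\|_{1}$. The last two estimates follow from \eqref{growth}, and from Lemma~\ref{gap} applied to $f$ and the minimizer in the definition of $\bar{\sigma}(\theta,1)$.
\end{proof}

\subsection{Variable coefficients}
We write $E=E_{k}$ and $\bar{E}=\bar{E}_{k}$, and $\dist_{r}$ for the distance in $\|\cdot\|_{r}$. We will use that $\sigma(\rho,R)\geq\sigma(\rho,r)\sigma(r,R)$, and the same for $\bar\sigma$.

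\begin{proof}[Proof of Theorem~\ref{expansion} for \eqref{robin}]
\emph{Step 1: One scale.} Let $w$ be a solution in $B_{r}^{+}$. Let $\bar{w}$ solve \eqref{robin} for the matrix $I$ in $B_{r/2}^{+}$, with $\bar{w}=w$ on the half-sphere. Testing both equations with $w-\bar{w}$ gives
\begin{equation*}
\int_{B_{r/2}^{+}}|\nabla(w-\bar{w})|^{2}+\int_{B_{r/2}'}V(w-\bar{w})^{2}=\int_{B_{r/2}^{+}}(I-A)\nabla w\cdot\nabla(w-\bar{w}).
\end{equation*}
Since $V\geq0$, the Poincar\'e and Caccioppoli inequalities give $\|w-\bar{w}\|_{r/2}\leq C\delta\|w\|_{r}$.

We apply Proposition~\ref{laplace} in $B_{r/2}^{+}$ to $\bar{w}-\bar{v}$, where $\bar{v}\in\bar{E}$ is closest to $w$ in $\|\cdot\|_{r}$. By \eqref{bar doubling}, $\bar{\sigma}(\theta r,r/2)\leq C\bar{\sigma}(\theta r,r)$. So we can fix a small $\theta=\theta(n,k,\gamma)$ such that $\bar{\sigma}(\theta r,r)\geq2\theta^{k+\gamma}$ and
\begin{equation}\label{one scale}
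\dist_{\theta r}(w,\bar{E})\leq\tfrac{1}{8}\bar{\lambda}(r)\dist_{r}(w,\bar{E})+C\delta\|w\|_{r},
\end{equation}
where $\bar{\lambda}(r)=\min\{\bar{\sigma}(\theta r,r),\theta^{k-\gamma}\}$. From now on constants may depend on $\theta$. In particular $\bar{\lambda}\geq c$. We take $\eta>0$ small, and then $\delta$ small compared to $\eta$.

\smallskip
\emph{Step 2: $E$ stays close to $\bar{E}$.} We claim that for all $r>0$ and $v\in E$,
\begin{equation}\label{cone}
\dist_{r}(v,\bar{E})\leq\eta\|v\|_{r}.
\end{equation}
For each $v=v_{P}$ this holds when $r$ is large, by \eqref{sobolev} applied to $v_{P}-P$ and $\bar{v}_{P}-P$. Suppose that it holds at $r$. Comparing $v$ with the closest element of $\bar{E}$, we get
\begin{equation*}
\|v\|_{\theta r}\geq\big((1-\eta)\bar{\sigma}(\theta r,r)-C\eta\big)\|v\|_{r}\geq\tfrac{1}{2}\bar{\sigma}(\theta r,r)\|v\|_{r}.
\end{equation*}
Then \eqref{one scale} gives $\dist_{\theta r}(v,\bar{E})\leq(\eta/4+C\delta)\|v\|_{\theta r}$, which implies \eqref{cone} at $\theta r$. This proves the claim. It also shows that $\|\cdot\|_{r}$ is a norm on $E$ and that
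\begin{equation*}
\sigma(\theta r,r)\geq\tfrac{1}{2}\bar{\sigma}(\theta r,r)\geq\theta^{k+\gamma},
\end{equation*}
which gives \eqref{doubling}. Since $E$ and $\bar{E}$ are subspaces of a Hilbert space with the same finite dimension, \eqref{cone} also holds with their roles exchanged:
\begin{equation}\label{cone2}
\dist_{r}(\bar{v},E)\leq\eta\|\bar{v}\|_{r}\quad\mbox{for all }\bar{v}\in\bar{E}.
\end{equation}

\smallskip
\emph{Step 3: Decay.} Let $\lambda(r)=\min\{\frac{1}{2}\sigma(\theta r,r),\theta^{k-\gamma}\}$, so that $\lambda\geq\bar{\lambda}/4$. By \eqref{one scale} and \eqref{cone2}, every solution $w$ in $B_{r}^{+}$ satisfies
\begin{equation*}
\dist_{\theta r}(w,E)\leq\dist_{\theta r}(w,\bar{E})+\eta\|w\|_{\theta r}\leq\big(\tfrac{1}{8}\bar{\lambda}(r)+C\delta+C\eta\big)\|w\|_{r}\leq\lambda(r)\|w\|_{r}.
\end{equation*}
Subtracting an element of $E$ from $w$, we get $\dist_{\theta r}(w,E)\leq\lambda(r)\dist_{r}(w,E)$.

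\smallskip
\emph{Step 4: Iteration.} Let $r_{j}=\theta^{j}r$ and $L_{j}=\|w\|_{r}\prod_{i<j}\lambda(r_{i})$. Let $v^{j}\in E$ be closest to $w$ in $\|\cdot\|_{r_{j}}$. Then $\|w-v^{j}\|_{r_{j}}\leq L_{j}$, and by \eqref{doubling}, $\|v^{j+1}-v^{j}\|_{r_{j}}\leq CL_{j}$. For $i\leq j$ it follows that
\begin{equation*}
\|v^{j+1}-v^{j}\|_{r_{i}}\leq CL_{j}\prod_{i\leq l<j}\sigma(r_{l+1},r_{l})^{-1}\leq C2^{i-j}L_{i}.
\end{equation*}
So $v^{j}$ converges to some $T^{k}w\in E$, and
\begin{equation*}
\|w-T^{k}w\|_{r_{i}}\leq CL_{i}\leq C\min\{2^{-i}\sigma(r_{i},r),\theta^{i(k-\gamma)}\}\|w\|_{r}.
\end{equation*}
Together with \eqref{doubling}, this gives \eqref{remainder} with $\theta^{\beta}=1/2$.

By the definition of $\sigma$, $T^{k}w$ is the only $v\in E$ with $\|w-v\|_{\rho}=o(\sigma(\rho,r))$ as $\rho\to0$. So it is linear in $w$ and does not depend on $r$ or $\gamma$. For $A=I$ it is the function $v$ of Proposition~\ref{laplace}. That proposition and \eqref{bar doubling} then give the case $\gamma=0$.
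\end{proof}

Note that $\eta$ can be made as small as we wish by decreasing $\delta$, without changing $\beta$ or $C$.

\section{Estimates of the ratio \texorpdfstring{$w/h$}{w/h}}\label{sec ratio}
We now use Theorem~\ref{expansion} with $\gamma=1$ and $k=1,2$, and let $\beta$ be the smaller of the two exponents. We write
\begin{equation*}
[w]_{x,r}=\|w\|_{x,r}/\|h\|_{x,r}.
\end{equation*}

\subsection{H\"older estimate}
The case $k=1$ gives the H\"older boundary Harnack principle, uniformly in $V$.

\begin{lemma}\label{holder}
If $w$ is a solution in $B_{r}^{+}(x)$, then $w/h$ extends continuously to $B_{r}'(x)$, and for $\rho\leq r$,
\begin{equation}\label{BH}
\sup_{B_{r/4}^{+}(x)}\Big|\frac{w}{h}\Big|\leq C[w]_{x,r},\qquad\Big[w-\frac{w}{h}(x)\,h\Big]_{x,\rho}\leq C\Big(\frac{\rho}{r}\Big)^{\beta}[w]_{x,r}.
\end{equation}
In particular, the oscillation of $w/h$ in $B_{\rho/4}^{+}(x)$ is at most $C(\rho/r)^{\beta}[w]_{x,r}$.
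\end{lemma}
\begin{proof}
Write $T_{x}^{1}w=a(x)h$. For $k=1$, \eqref{remainder} reads $[w-a(x)h]_{x,\rho}\leq C(\rho/r)^{\beta}[w]_{x,r}$. Hence $|a(x)|+[w]_{x,\rho}\leq C[w]_{x,r}$.

Next we show that $h(x,y)\geq c\|h\|_{x,2y}$. The function $h$ is a nonnegative subsolution of the conormal problem. So $h\leq C\|h\|_{x,4y}\leq C\|h\|_{x,2y}$ in $B_{2y}^{+}(x)$, by \eqref{doubling}. Therefore, for a small $c$, the points of height at most $cy$ carry at most half of $\int_{B_{2y}^{+}(x)}h^{2}$. The interior Harnack inequality gives the claim.

Let $(x',y)\in B_{r/4}^{+}(x)$. By the claim, the interior $L^{\infty}$ estimate and the first paragraph,
\begin{equation*}
\Big|\frac{w}{h}(x',y)\Big|\leq C[w]_{x',2y}\leq C[w]_{x',r/2}\leq C[w]_{x,r}.
\end{equation*}
Applying this to $w-a(x)h$ in $B_{\rho}^{+}(x)$ shows that $w/h$ tends to $a(x)$ at $x$. The same holds at every point of $B_{r}'(x)$.
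\end{proof}

\subsection{Non-degeneracy}
We show that $E_{2}$ separates points, at every scale.

\begin{proposition}\label{separation}
Let $\delta=\delta(n)$ be small. For distinct $x,x'\in\R^{n}$ and $\rho=5|x-x'|$, there is $v\in E_{2}\setminus\{0\}$ with
\begin{equation*}
\Big|\frac{v}{h}(x')-\frac{v}{h}(x)\Big|\geq c(n)\,[v]_{x,\rho}.
\end{equation*}
\end{proposition}
\begin{proof}
We may assume $x=0$ and $|x'|=1$. In Steps 1--3 we take $A=I$.

\smallskip
\emph{Step 1: $Y$ is a diffeomorphism of $\R^{n}$.} By Hopf's lemma and \eqref{robin}, $h>0$ on $\R^{n}$. So $Y$ is smooth there. Suppose that $b\cdot Y|_{\R^n}$ has a critical point $z$, for some $b\in\R^{n}$. Then the trace of $h\,b\cdot(Y-Y(z))\in E_{2}$ vanishes to order at least $2$ at $z$. By the uniqueness in Proposition~\ref{laplace}, this function is zero, so $b=0$. Thus $Y$ is a local diffeomorphism.

Outside a compact set, $v_{P}-P\in\cH$ is harmonic with zero Neumann data, so it tends to zero at infinity. Hence $Y$ is proper. It is then a covering map of $\R^{n}$, and so a diffeomorphism.

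\smallskip
\emph{Step 2: Lifting a segment.} Let
\begin{equation*}
\Theta=\max\Big\{\Big|\frac{v}{h}(x')-\frac{v}{h}(0)\Big|:v\in E_{2},\ [v]_{0,5}=1\Big\}.
\end{equation*}
Consider the curve $x_{s}=Y^{-1}((1-s)Y(0)+sY(x'))$. Let $s_{0}\leq1$ be the first time at which $|x_{s}|=1$, and set $z=x_{s_{0}}$. Let $\varepsilon\in(0,1/4)$, and let $w$ be a solution in $\{0<y<\varepsilon\}$.

For $s\leq s_{0}$, put $v=T_{x_{s}}^{2}w$. The traces of $w$ and $v$ agree to first order at $x_{s}$, and $v/h$ is an affine function of $Y$. Therefore
\begin{equation*}
\Big|\frac{d}{ds}\frac{w}{h}(x_{s})\Big|=\Big|\frac{v}{h}(x')-\frac{v}{h}(0)\Big|\leq\Theta\,[v]_{0,5}.
\end{equation*}
By \eqref{bar doubling} and Proposition~\ref{laplace}, $\|v\|_{0,5}\leq C_{\varepsilon}\|v\|_{x_{s},\varepsilon/2}\leq C_{\varepsilon}\|w\|_{x_{s},\varepsilon/2}$. Integrating in $s$,
\begin{equation}\label{lift}
\Big|\frac{w}{h}(z)-\frac{w}{h}(0)\Big|\leq\frac{C_{\varepsilon}\Theta}{\|h\|_{0,5}}\sup_{\{y<\varepsilon/2\}}|w|.
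\end{equation}

\smallskip
\emph{Step 3: A solution that separates $0$ and $z$.} Let $\mathcal{G}$ be the Green function of \eqref{robin} in the half-space. It is positive and symmetric, and it is at most the Neumann Green function. Take $X_{\varepsilon}=(z,\varepsilon)$ and $w=\mathcal{G}(\cdot,X_{\varepsilon})$, so that $w\leq C|X-X_{\varepsilon}|^{1-n}$. By \eqref{BH} in $B_{1/2}^{+}$,
\begin{equation*}
\frac{w}{h}(0)\leq\frac{C}{\|h\|_{0,5}},\quad\mbox{with }C\mbox{ independent of }\varepsilon.
\end{equation*}

For a lower bound at $z$, let $K=\mathcal{G}(z,\cdot)$. It is positive and harmonic in the half-space, so its Poisson representation gives $\fint_{B_{4\varepsilon}^{+}(z)}K\leq CK(X_{\varepsilon})=Cw(z)$. Its even extension is subharmonic away from $z$. Hence $K\leq Cw(z)$ for $\varepsilon\leq|X-z|\leq2\varepsilon$. Let $\zeta$ be a radial cutoff about $z$, equal to $1$ in $B_{\varepsilon}(z)$ and supported in $B_{2\varepsilon}(z)$. Then $\zeta h$ satisfies the Robin condition. By the Caccioppoli inequality and the subharmonicity of $h^{2}$,
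\begin{equation*}
h(z)=-\int K\,\Delta(\zeta h)\leq Cw(z)\,\varepsilon^{n-1}\|h\|_{z,4\varepsilon}\leq Cw(z)\,\varepsilon^{n-1}\|h\|_{0,5}.
\end{equation*}
Now \eqref{lift} gives $c\varepsilon^{1-n}-C\leq C_{\varepsilon}\Theta$. Fixing a small $\varepsilon=\varepsilon(n)$, we obtain $\Theta\geq c(n)$.

\smallskip
\emph{Step 4: Variable coefficients.} The statement does not change if $h$ is multiplied by a positive constant. So in this step we normalize $\|h\|_{0,5}=\|\bar{h}\|_{0,5}=1$. Let $\bar{v}\in\bar{E}_{2}$ be the maximizer in Step 2. By \eqref{cone2}, $\|h-\bar{h}\|_{0,5}\leq2\eta$, and there is $v\in E_{2}$ with $\|v-\bar{v}\|_{0,5}\leq\eta$.

For $z\in\{0,x'\}$, put $a=(v/h)(z)$ and $\bar{a}=(\bar{v}/\bar{h})(z)$. By \eqref{BH}, $|a|\leq C$, and for $s\leq1$,
\begin{align*}
|a-\bar{a}|\,\|\bar{h}\|_{z,s}&\leq\|v-ah\|_{z,s}+\|\bar{v}-\bar{a}\bar{h}\|_{z,s}+\|v-\bar{v}\|_{z,s}+|a|\,\|h-\bar{h}\|_{z,s}\\
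&\leq Cs^{\beta}\|\bar{h}\|_{z,s}+C_{s}\eta.
\end{align*}
Since $\|\bar{h}\|_{z,s}\geq cs$, we can choose $s$ and then $\eta$ so that $|a-\bar{a}|\leq c(n)/4$ at both points. This proves the proposition.
\end{proof}

\section{\texorpdfstring{$C^{1,\alpha}$}{C1a} boundary Harnack for the Robin condition}\label{sec main}
\begin{proof}[Proof of Theorem~\ref{main} for \eqref{robin}]
Let $|P|$ be a fixed norm on $\mathcal{P}_{2}$. In Steps 1 and 2 we take $x,x'\in B_{R}'$, and constants may depend on $R\geq1$.

\smallskip
\emph{Step 1: Unit scale.} We claim that $\|v_{P}\|_{x,1/4}$ is comparable to $|P|$. The construction in Appendix~\ref{app} gives $\|\nabla(v_{P}-P)\|_{L^{2}}\leq C|P|$. By \eqref{sobolev} this gives the upper bound, and also $\|v_{P}\|_{x,L}\geq c|P|$ for a fixed large $L$. The lower bound then follows from \eqref{doubling}.

By local boundedness and Lemma~\ref{holder}, $h$ and $Y$ are bounded on bounded sets, and $|Y(x)-Y(x')|\leq C|x-x'|^{\beta}$.

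\smallskip
\emph{Step 2: Injectivity.} Define
\begin{equation*}
m_{x}(\rho)=\min\{[v_{P}]_{x,\rho}:P\in\mathcal{P}_{2},\ |P|=1\}.
\end{equation*}
By \eqref{doubling}, and because $h\in E_{2}$, we have $c\rho^{3}\leq m_{x}(\rho)\leq C$ for $\rho\leq10R$. For $\rho\leq1/4$, $m_{x}(\rho)$ is comparable to $\sigma_{x}(\rho,1/4)/\|h\|_{x,\rho}$. Since $v_{P}/h=P(Y)$, Proposition~\ref{separation} gives
\begin{equation}\label{inj}
|Y(x')-Y(x)|\geq c\,m_{x}(\rho)\geq c\rho^{3},\qquad\rho=5|x-x'|.
\end{equation}
So $Y$ is continuous and injective on $\R^{n}$. It is proper, as in Step 1 of Proposition~\ref{separation}. By invariance of domain it is a homeomorphism onto $\R^{n}$. This proves (a).

\smallskip
\emph{Step 3: The first order expansion.} We only use that $w$ is a solution in $B_{3/4}^{+}$, and we normalize $\|w\|_{L^{2}(B_{3/4}^{+})}=1$. For $x\in\overline{B_{1/2}'}$ write
\begin{equation}\label{jet}
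T_{x}^{2}w=h\,\big(a(x)+b(x)\cdot(Y-Y(x))\big).
\end{equation}
By \eqref{remainder} with $r=1/4$ and Step 1, we have $|a(x)|+|b(x)|\leq C$ and
\begin{equation}\label{relative}
[w-T_{x}^{2}w]_{x,\rho}\leq C\rho^{\beta}m_{x}(\rho)\quad\mbox{for }\rho\leq1/4.
\end{equation}
Letting $\rho\to0$ and using \eqref{BH}, we see that $a(x)=(w/h)(x)$.

Let $x'\in\overline{B_{1/2}'}$ with $0<\rho=5|x-x'|\leq1/8$, and set $\alpha=\beta/3$. We apply \eqref{BH} to $w-T_{x}^{2}w$ in $B_{\rho}^{+}(x)$, and then \eqref{relative} and \eqref{inj}. This gives
\begin{equation}\label{W1}
|a(x')-a(x)-b(x)\cdot(Y(x')-Y(x))|\leq C\rho^{\beta}m_{x}(\rho)\leq C|Y(x')-Y(x)|^{1+\alpha}.
\end{equation}
By \eqref{doubling}, the norms $\|\cdot\|_{x',2\rho}$ and $\|\cdot\|_{x,\rho}$ are comparable on $E_{2}$. So \eqref{relative} at the two points gives $[T_{x}^{2}w-T_{x'}^{2}w]_{x,\rho}\leq C\rho^{\beta}m_{x}(\rho)$. By the definition of $m_{x}$,
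\begin{equation}\label{W2}
|b(x')-b(x)|\leq C\rho^{\beta}\leq C|Y(x')-Y(x)|^{\alpha}.
\end{equation}
For $\rho>1/8$ the final bounds in \eqref{W1} and \eqref{W2} are trivial, by \eqref{inj}. Whitney's extension theorem now gives $G$ with $\|G\|_{C^{1,\alpha}(\R^{n})}\leq C$ and
\begin{equation}\label{G}
G(Y(x))=a(x),\qquad\nabla G(Y(x))=b(x)\qquad\mbox{on }\overline{B_{1/2}'}.
\end{equation}
This proves (b).
\end{proof}

Appendix~\ref{app} completes the proofs of Theorems~\ref{main} and~\ref{expansion}, and shows that \eqref{jet} and \eqref{G} also hold for a slit.

\section{Proof of Theorem~\ref{signorini}}
\emph{Step 1: $u$ solves \eqref{slit}.} Let $\zeta\in C_{c}^{\infty}(B_{1})$. The functions $\zeta(u-\varepsilon)_{+}$ vanish near $S$ and converge to $\zeta u_{+}$, while $\zeta u_{-}$ has zero trace. So $\zeta u\in\cH_{S}$. If $\phi\in C_{c}^{\infty}(B_{1})$ vanishes near $S$, then $\pm\varepsilon\phi$ are admissible variations for small $\varepsilon$. Hence $u$ is a solution, and Theorem~\ref{main} gives $G$.

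\smallskip
\emph{Step 2: The contact set.} Let $x\in B_{1/2}'$. If $u(x)>0$, then $G(Y(x))>0$, because $h$ is locally bounded. Conversely, suppose $G(Y(x))>0$. By the continuity of $u/h$, we have $u>0$ in some $B_{\rho}^{+}(x)$. Since $u$ is a supersolution of the conormal problem, the weak Harnack inequality gives $u(x)>0$. So $S=\{G\circ Y\leq0\}$ in $B_{1/2}'$.

\smallskip
\emph{Step 3: The alternative.} At a free boundary point, $G(Y(x_{0}))=0$. If $\nabla G(Y(x_{0}))\neq0$, then (i) follows from the implicit function theorem, since $Y$ is a homeomorphism. Otherwise $T_{x_{0}}^{2}u=0$, by \eqref{jet} and \eqref{G}. Then \eqref{remainder} gives $\|u\|_{x_{0},\rho}\leq C\rho^{2-\gamma}\|u\|_{L^{2}(B_{1}^{+})}$ for $\rho\leq1/2$. The local boundedness estimate for the subsolution $|u|$ gives (ii).\qed

\appendix
\section{From Robin conditions to slits}\label{app}
For $F\in\cH^{*}$, the Lax--Milgram lemma gives a unique $g\in\cH_{S}$ with $\int A\nabla g\cdot\nabla\phi=F(\phi)$ for all $\phi\in\cH_{S}$. It also gives a unique $g^{V}\in\cH$ with
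\begin{equation*}
\int A\nabla g^{V}\cdot\nabla\phi+\int_{\R^{n}}Vg^{V}\phi=F(\phi)\quad\mbox{for all }\phi\in\cH.
\end{equation*}
Both have norm at most $C\|F\|$. We use two kinds of data.

First, let $\zeta_{0}$ be a radial cutoff equal to $1$ on $B_{3}$, and let $F(\phi)=\int\phi\,\Delta((1-\zeta_{0})P)$. Then $v_{P}=(1-\zeta_{0})P+g$ for the slit, and $v_{P}=(1-\zeta_{0})P+g^{V}$ for \eqref{robin}. Uniqueness follows by testing the equation for the difference of two candidates with that difference.

Second, let $w$ be a solution for the slit in $B_{r}^{+}(x)$, and let $\zeta\in C_{c}^{\infty}(B_{r}(x))$ equal $1$ on $B_{3r/4}(x)$. Then $g=\zeta w$ corresponds to
\begin{equation*}
F(\phi)=\int(wA\nabla\zeta\cdot\nabla\phi-\phi A\nabla w\cdot\nabla\zeta),
\end{equation*}
and for this $F$ the function $g^{V}$ solves \eqref{robin} in $B_{3r/4}^{+}(x)$.

\begin{lemma}
Given finitely many $F\in\cH^{*}$, there are $0\leq V_{i}\in C_{c}^{\infty}(B_{2}')$ such that $g^{V_{i}}\to g$ in $L^{2}_{loc}(\overline{\R^{n+1}_{+}})$ for each of them.
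\end{lemma}
\begin{proof}
For $i\geq2$, choose $0\leq\chi_{i}\in C_{c}^{\infty}(\R^{n})$ with $\{\chi_{i}>0\}=\{\dist(\cdot,S)<1/i\}$. The closed spaces $\cH_{i}=\{\phi\in\cH:\chi_{i}\phi=0\mbox{ on }\R^{n}\}$ increase, and their union is a dense subspace of $\cH_{S}$. By C\'ea's lemma, the solutions $g_{i}$ of the problem posed in $\cH_{i}$ converge to $g$ in $\cH$.

Now fix $i$, take $V=m\chi_{i}$ and let $m\to\infty$. Then $g^{V}$ is bounded in $\cH$, and $\int\chi_{i}(g^{V})^{2}\leq C/m$. Every weak limit lies in $\cH_{i}$ and solves the problem in $\cH_{i}$, so it equals $g_{i}$. We conclude by Rellich's theorem and a diagonal choice.
\end{proof}

We apply the lemma to a basis of $\mathcal{P}_{k}$ and to $\zeta w$. We obtain Robin solutions $v_{P,i}\to v_{P}$ in $L^{2}_{loc}$, and $w_{i}\to w$ in $L^{2}(B_{3r/4}^{+}(x))$.

The inequality $\|v_{P,i}\|_{x,\rho}\geq c(\rho/r)^{k+\gamma}\|v_{P,i}\|_{x,r}$ passes to the limit for all $\rho\leq r$. So each $\|\cdot\|_{x,\rho}$ is a norm on $E_{k}$, the quantities $\sigma_{x}$ converge, and \eqref{doubling} holds. The expansions of $w_{i}$ at $x$ are of the form $v_{P_{i},i}$ with $P_{i}$ bounded. Along a subsequence we get \eqref{remainder} with $3r/4$ in place of $r$. By \eqref{doubling}, this implies \eqref{remainder} itself. Uniqueness follows as before. This proves Theorem~\ref{expansion}.

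For Theorem~\ref{main}, the ratios $w_{i}/h_{i}$ and $Y_{i}$ converge locally uniformly in $\{y>0\}$, by interior estimates. By Lemma~\ref{holder} the convergence is locally uniform up to $\R^{n}$. So the limits extend continuously to $\R^n$, and the upper and lower bounds for $|Y(x)-Y(x')|$ hold on every ball. As in Section~\ref{sec main}, $Y$ is then a homeomorphism. Finally, a subsequence of the functions $G_{i}$ converges in $C^{1}_{loc}$ to a function $G$ with $\|G\|_{C^{1,\alpha}}\leq C\|w\|_{L^{2}(B_{1}^{+})}$, and the identities $w/h=G\circ Y$, \eqref{jet} and \eqref{G} pass to the limit. This proves Theorem~\ref{main}.

\end{document}
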